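\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}

\title[Anosov Liouville rigidity]{The Symplectomorphism Question for Anosov Liouville Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

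\begin{document}

\begin{abstract}
An oriented Anosov flow on a closed three-manifold $M$ determines a Liouville structure on $\R\times M$. We prove that every symplectomorphism between two such manifolds, with no condition at infinity, forces the actions of the fundamental group on the two stable leaf spaces to be conjugate. We deduce that the Liouville manifolds are symplectomorphic if and only if the flows are orbit equivalent by a homeomorphism respecting the stable coorientations. This answers a question of Bowden and Massoni in a stronger form than was asked. The flows need not be transitive, and the three-manifolds are arbitrary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected three-manifold and let $\varphi$ be a smooth Anosov flow on $M$ with generator $X$. We assume that $\varphi$ is \emph{oriented}, meaning that the strong bundles $E^s$ and $E^u$ are oriented. By work of Mitsumatsu and Hozoori \cite{Mit,Hoz1}, there are smooth contact forms $\alpha_\pm$ that vanish on $X$, are positive on $E^u$, have opposite signs on $E^s$, and make
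\begin{equation}\label{eq:V}
 V(\varphi)=\bigl(\R_s\times M,\ \lambda=e^{-s}\alpha_-+e^s\alpha_+\bigr)
\end{equation}
an exact symplectic manifold; see also \cite{Mas}. This is the \emph{Anosov Liouville manifold} of $\varphi$. For large $R$ it is the completion of the Liouville domain $W(\varphi)=[-R,R]\times M$. Up to isomorphism it does not depend on $\alpha_\pm$; see Lemma~\ref{lem:model}.

An \emph{orbit equivalence} is a homeomorphism taking oriented orbits to oriented orbits. We call it \emph{cooriented} if it preserves the coorientation of the weak stable foliation given by $E^u$. This condition is natural here, since reversing $E^u$ replaces $\lambda$ by $-\lambda$.

Cieliebak--Lazarev--Massoni--Moreno began the study of the Floer theory of $V(\varphi)$ as a source of invariants of $\varphi$ \cite{CLMM}. Bowden--Massoni proved that a cooriented orbit equivalence gives rise to an exact symplectomorphism \cite[Theorem~C]{BoM}. They asked about the converse.

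\begin{question}[Symplectomorphism question]\label{q:main}
If $V(\varphi_0)$ and $V(\varphi_1)$ are symplectomorphic, must $\varphi_0$ and $\varphi_1$ be orbit equivalent?
\end{question}

In \cite[Question~3]{BoM} the symplectomorphism is required to be exact and to preserve the Liouville forms near infinity, so that it identifies the contact structures $\ker\alpha_\pm$. It is noted there that this version has a positive answer for skew $\R$-covered flows, by \cite{BM,Mar}. The closest later result is due to Bowden--Colin \cite{BC}. They show that the two contact structures determine the unoriented free homotopy classes of periodic orbits. Using Barthelm\'e--Frankel--Mann \cite{BFrM}, they conclude that the contact structures determine the flow when $M$ is hyperbolic, and more generally for transitive flows without transverse tori or Klein bottles.

Two difficulties separate these results from Question~\ref{q:main}. A general symplectomorphism is not known a priori to preserve the contact structures at infinity, and in higher dimensions it need not do so \cite{Cou}. Moreover, the free homotopy classes of periodic orbits do not always determine the flow \cite{BFeM}. We answer the question in full.

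\begin{theorem}[Anosov Liouville rigidity]\label{thm:main}
Let $\varphi_0$ and $\varphi_1$ be oriented Anosov flows on closed connected three-manifolds $M_0$ and $M_1$. Then $V(\varphi_0)$ and $V(\varphi_1)$ are symplectomorphic if and only if there is a cooriented orbit equivalence from $\varphi_0$ to $\varphi_1$.

More precisely, an isomorphism $\pi_1M_0\to\pi_1M_1$ is induced by a symplectomorphism if and only if it is induced by a cooriented orbit equivalence.
\end{theorem}

Only the restrictions of the symplectomorphism and its inverse to compact sets are used. Most of the paper is devoted to the next theorem, in which $\Lambda_i$ denotes the leaf space of the weak stable foliation of $\varphi_i$ in the universal cover.

\begin{theorem}[Leaf space rigidity]\label{thm:leaf}
Suppose there are exact symplectic embeddings
\[
 W(\varphi_1)\longrightarrow V(\varphi_0),\qquad W(\varphi_0)\longrightarrow V(\varphi_1)
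\]
inducing mutually inverse isomorphisms of fundamental groups. Then there is an orientation-preserving homeomorphism $\Lambda_0\to\Lambda_1$ that is equivariant for these isomorphisms.
\end{theorem}

\subsection*{Outline of the proof}
\begin{enumerate}
\item The universal cover of $V(\varphi)$ is one half of the cotangent bundle of the orbit space. Each stable leaf gives a Lagrangian plane, namely its positive conormal bundle. Each half of a periodic unstable leaf gives a \emph{test Lagrangian}, whose primitive is a coordinate on an interval of the leaf space.

\item An embedding of $W(\varphi_1)$ in $V(\varphi_0)$ lets us intersect the leaves of $\varphi_1$ with a test Lagrangian of $\varphi_0$. As the leaf moves upward, the endpoints of the Floer barcode increase. A parity argument shows that some endpoint crosses a long interval while remaining far from its partner.

\item Such an endpoint survives rescaling by the Liouville flow. We rescale near periodic orbits of $\varphi_0$ and apply Sard's theorem. This assigns periodic leaves of $\varphi_1$ to periodic leaves of $\varphi_0$, compatibly with their order.

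\item With embeddings in both directions, the assignment is an order isomorphism between dense subsets of the leaf spaces, unless the flows are skew. For skew flows we use a theorem of Barthelm\'e--Mann.

\item A conjugacy of leaf spaces induces quasi-isometries between corresponding leaves. Straightening the images of orbits gives an orbit equivalence.
\end{enumerate}

Several of these ideas have precedents. The projectivized form of the model in (i) goes back to Barbot \cite{Bar01}, and the Lagrangian weak stable foliation is studied by Hozoori \cite{Hoz2}. Following bars through a family is the vineyard construction of \cite{CEM}, a relative of the rulings of Chekanov--Pushkar \cite{CP}. Monotonicity of critical values under positive isotopies is used in \cite{CN,CFP}, and contraction of Lagrangians by conformally symplectic maps in \cite{AHV}. The straightening in (v) follows a method of Ghys \cite{Ghy}.

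\subsection*{Organization of the paper}
Section~\ref{sec:prelim} states the results on Anosov flows that we quote. Section~\ref{sec:model} constructs the Lagrangians, and Section~\ref{sec:floer} sets up their Floer theory. Sections~\ref{sec:sweep} and~\ref{sec:periodic} carry out steps (ii) and (iii). Section~\ref{sec:flow} recovers a flow from its leaf space. Theorems~\ref{thm:leaf} and~\ref{thm:main} are proved in Sections~\ref{sec:leafproof} and~\ref{sec:mainproof}, and Section~\ref{sec:one} records what a single embedding implies.

\section{Conventions and preliminary facts}\label{sec:prelim}

All flows are smooth and oriented. We write $G=\pi_1M$, and tildes denote universal covers. Floer complexes and intersection numbers have coefficients in $\Z/2$.

\subsection{The orbit space and the leaf space}
We use the following basic facts from \cite{Bar95,Fen94}. The orbit space $\cO$ of the lifted flow is a smooth plane, and $\wt M\to\cO$ is a principal $\R$-bundle. In particular $M$ is aspherical. The weak foliations project to transverse foliations of $\cO$ by properly embedded smooth lines, which vary continuously in the local $C^\infty$ topology. The stable leaf space $\Lambda$ is a simply connected one-manifold, possibly non-Hausdorff, oriented by $E^u$. A leaf meets a foliation box of $\wt M$ in at most one plaque.

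Write $x<y$ if a positive transversal runs from $x$ to $y$. This is a $G$-invariant partial order on $\Lambda$. The leaves met by such a transversal form a compact interval $[x,y]$, consisting of $x$, $y$, and the leaves that separate $x$ from $y$ in $\wt M$. A connected set meeting $x$ and $y$ therefore meets every leaf of $[x,y]$.

The stabilizer of a leaf is trivial or infinite cyclic. In the second case the leaf is \emph{periodic}. Periodic stable leaves are countable and dense, and so are periodic unstable leaves. If $g\ne1$ fixes $x\in\Lambda$, then it fixes a unique point $p\in\cO$ on $x$, which is a saddle with positive eigenvalues. The leaf $x$ is an attracting fixed point of $g$ in $\Lambda$ exactly when $g$ translates the orbit $p$ forward. In that case $g$ contracts the unstable leaf of $p$ to $p$, and $g^{-1}$ contracts the stable leaf to $p$.

Recall that a flow is \emph{skew} if $\Lambda\cong\R$ and it is not orbit equivalent to a suspension.

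\begin{definition}
An element $g\in G$ is \emph{solitary} if it has an attracting fixed leaf and no positive power of $g$ fixes any other leaf. That leaf is then also called solitary.
\end{definition}

Every nonzero power of a solitary element has cyclic centralizer, because the centralizer preserves the unique fixed leaf.

\subsection{Structure theorems}

\begin{theorem}[Fenley; Barthelm\'e--Bonatti--Mann]\label{thm:structure}
\leavevmode
\begin{enumerate}
\item If $g\neq1$ fixes two distinct leaves, then it has both an attracting and a repelling fixed leaf.
\item Given two or more pairwise non-separated leaves, some $g\ne1$ fixes all of them.
\item If the flow is not skew, then the solitary leaves are dense in $\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}[Source]
Two orbits fixed by $g$ are joined by a chain of lozenges, and $g$ translates consecutive corners in opposite directions \cite{Fen95}. This gives (i), and shows that the stable leaf of a periodic orbit that is not a corner is solitary. Part (ii) is due to Fenley \cite{Fen98}; see also \cite[Section~2]{BBM}. For flows that are not $\R$-covered, the leaves of non-corner periodic orbits are dense by \cite[Section~6]{BBM}, with no transitivity assumption. A suspension has no lozenges, so all its periodic leaves are solitary.
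\end{proof}

By (ii) and cyclicity of stabilizers, a solitary leaf is separated in $\Lambda$ from every other leaf.

\begin{theorem}[Barthelm\'e--Mann]\label{thm:skew}
For a skew flow, one can identify $\Lambda$ with $\R$ so that $G$ commutes with integer translations, and every nontrivial element with a fixed leaf has exactly one attracting and one repelling fixed leaf modulo $\Z$. If two skew flows have the same group $G$, and the same elements have fixed leaves, then the two actions on $\R$ are conjugate by a homeomorphism, which may reverse orientation.
\end{theorem}

\begin{proof}[Source]
See \cite[Theorem~1.1 and Section~2.1]{BM}. The description of the action is due to Barbot and Fenley.
\end{proof}

\begin{theorem}[Fenley; Barbot]\label{thm:fan}
\leavevmode
\begin{enumerate}
\item The weak stable leaves in $\wt M$ are uniformly Gromov hyperbolic in their path metrics, and the orbits are uniform quasigeodesics in them. The orbits in one leaf share their forward ideal point, and every other ideal point is the backward ideal point of exactly one orbit.
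\item An equivariant homeomorphism between the orbit spaces of two Anosov flows that preserves the stable foliations is induced by an orbit equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}[Source]
For (i) see \cite{Fen94} and \cite[Section~2]{CF}. Part (ii) is \cite[Th\'eor\`eme~3.4]{Bar95}.
\end{proof}

\section{The cotangent model and its Lagrangians}\label{sec:model}

\subsection{The model}
Let $T^*_+\cO$ be the set of covectors that are positive on the oriented unstable direction. Write $Z$ for the Liouville field of $V=V(\varphi)$ and $Z^t$ for its flow.

\begin{lemma}[Cotangent model]\label{lem:model}
There is a $G$-equivariant diffeomorphism $\wt V\to T^*_+\cO$ that pulls the canonical one-form back to $\lambda$.
\end{lemma}

\begin{proof}
At $m\in\wt M$, the forms $\alpha_\pm$ define covectors at the orbit $p$ of $m$. Put
\[
 \Pi(s,m)=(p,\ e^{-s}\alpha_-+e^s\alpha_+).
\]
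This map is equivariant and pulls the canonical form back to $\lambda$. Hence it is a local diffeomorphism taking $Z$ to the radial field of the fibers.

Fix $m$, and let $a_\pm(t)\in T_p^*\cO$ be the covectors defined by $\alpha_\pm$ at $\varphi^t(m)$. The ray annihilating the stable direction divides the fiber of $T^*_+\cO$ into two quadrants, one containing $a_+(t)$ and the other $a_-(t)$. By the contact condition, the rays through $a_\pm(t)$ turn strictly monotonically. By hyperbolicity, they tend to the dividing ray as $t\to+\infty$ and to the boundary of the half-plane as $t\to-\infty$. The sectors between them are thus nested and exhaust the half-plane.

It also follows that $h_\pm>0$ in the formula $\mathcal L_X\alpha_\pm=g_\pm\alpha_\pm+h_\pm\alpha_\mp$. Nondegeneracy of $d\lambda$ says that $\Delta=g_++g_-+e^{2s}h_++e^{-2s}h_-$ does not vanish, and solving for the radial field gives
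\[
 Z=\frac2\Delta X+\Bigl(1-\frac{2(g_++e^{-2s}h_-)}{\Delta}\Bigr)\partial_s .
\]
So $Z$ is complete and points outward for large $|s|$. The preimage under $\Pi$ of a ray in the fiber over $p$ is a graph over a nonempty interval of $t$. It is therefore a single trajectory of $Z$, and maps bijectively to the ray.
\end{proof}

From now on we identify $\wt V$ with $T^*_+\cO$. The next statement holds for every choice of $R$ in $\wt W=[-R,R]\times\wt M$.

\begin{lemma}[Properness]\label{lem:proper}
Let $e$ be a continuous positive vector field on $\cO$ tangent to the unstable leaves. Then $(p,\xi)\mapsto(p,\xi(e))$ is a proper map $\wt W\to\cO\times(0,\infty)$.
\end{lemma}

\begin{proof}
At $(s,\varphi^t(m))$ with $|s|\le R$, the number $\xi(e)$ is comparable to the length of the vector in $E^u$ that represents $e$ at $\varphi^t(m)$. This length tends to $0$ as $t\to-\infty$ and to $\infty$ as $t\to+\infty$, locally uniformly in $m$.
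\end{proof}

\subsection{Leaves and test Lagrangians}
Choose a compatible almost-complex structure on $V$ that is $Z$-invariant outside a compact set. The associated metric on $\wt V$ is complete and has bounded geometry. A properly embedded Lagrangian is \emph{tame} if its second fundamental form is bounded and it has a tubular neighborhood of uniform radius.

For $y\in\Lambda$, let $L_y\subset\wt V$ be the positive conormal bundle of the line $y\subset\cO$. The form $\lambda$ vanishes on $L_y$. These planes foliate the preimage $\wt\Sigma$ of the compact hypersurface
\[
 \Sigma=\{\lambda|_{E^s}=0\}\subset V.
\]
It is the graph of a continuous function on $M$, and $L_y$ is the part of $\wt\Sigma$ over the weak stable leaf $y$. We always take $R$ so large that $\Sigma\subset\operatorname{int}W$. Since $\Sigma$ is compact and a leaf meets each lifted foliation box in at most one plaque, the $L_y$ are uniformly tame.

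Next let $a\in G$ translate an orbit $p$ forward, and let $\hat u\subset\cO$ be the unstable leaf of $p$. Sternberg's theorem \cite{Ste} gives an increasing smooth coordinate $z\colon\hat u\to\R$ with $z\circ a=z/\nu$, where $\nu>1$. Let $u$ be either component of $\hat u\setminus\{p\}$. Put $S=\log z$ if $z>0$ on $u$, and $S=-\log(-z)$ otherwise. Then $S\colon u\to\R$ is an increasing diffeomorphism, and
\begin{equation}\label{eq:period}
 S\circ a=S\mp\log\nu .
\end{equation}
The stable leaves crossing $u$ form an open interval $I(u)\subset\Lambda$, on which we also use $S$ as a coordinate. These intervals cover $\Lambda$, because every stable leaf crosses infinitely many periodic unstable leaves and contains at most one periodic orbit. The \emph{test Lagrangian} of $u$ is
\[
 T=\{(q,\xi): q\in u,\ \xi|_{T_qu}=dS\}\subset\wt V .
\]
We regard $S$ as a function on $T$, so that $\lambda|_T=dS$.

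\begin{lemma}[Test Lagrangians]\label{lem:test}
The Lagrangian $T$ is tame and $a$-invariant. The function $S$ is proper on $T\cap\wt W$ for every $R$. Each level set of $S$ in $T$ is a line running from $s=-\infty$ to $s=+\infty$.
\end{lemma}

\begin{proof}
Invariance follows from \eqref{eq:period}, and properness from Lemma~\ref{lem:proper}. A level set is an affine line in a cotangent fiber. Its ends leave every $\wt W$, and they lie on opposite sides of $\wt\Sigma$, since there $\xi$ has opposite signs on the stable direction.

For tameness, let $H\subset\wt V$ be the closed hypersurface of covectors based on $\hat u$. The function $\mu=z\,\xi(\partial_z)$ is an $a$-invariant submersion on $H$, and $T$ is one of the levels $\{\mu=\pm1\}$. Modulo $a$ we may assume $\xi(\partial_z)\in[1,\nu]$, so Lemma~\ref{lem:proper} shows that $\mu$ is proper on $(H\cap\wt W)/\langle a\rangle$. Consequently the levels $\{\mu=c\}$ with $|c|\le1$ satisfy uniform tameness bounds in any fixed $\wt W$. Now $Z^{-t}(T)=\{\mu=\pm e^{-t}\}$ is such a level for $t\geq0$, and on the ends $Z^t$ multiplies the metric by $e^t$. The bounds therefore hold along all of $T$.
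\end{proof}

\section{Floer barcodes in an action window}\label{sec:floer}

Fix a test Lagrangian $T\subset\wt V$ and a number $N>0$. A Lagrangian $L$ with a primitive $P$ of $\lambda|_L$ is \emph{admissible} if $L$ is tame, $L$ lies in some $\wt W$, and $P$ is bounded. A family is \emph{uniformly admissible} if these three bounds are uniform.

The \emph{action} of a point of $T\cap L$ is the value of $S-P$, and $\Spec(L)$ is the set of actions. The intersection need not be compact, but the action is proper on it by Lemma~\ref{lem:test}. Hence $\Spec(L)$ is closed. It has measure zero by Sard's theorem, since locally the actions are the critical values of a smooth function.

\subsection{Confinement}
Choose an interval between $[0,N]$ and $[-1,N+1]$ whose endpoints are not in $\Spec(L)$, and call it the \emph{window}. Suppose the intersections with action in the window are transverse. They are then finite in number, and they generate a Floer complex \cite{Flo} whose differential lowers the action. As usual, the almost-complex structure is perturbed slightly near the generators. Exactness excludes bubbling, and strips between generators can break only at actions in the window. It remains to see that strips do not escape to infinity.

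\begin{lemma}[Confinement]\label{lem:confine}
For a uniformly admissible family, all holomorphic strips between generators lie in one compact subset of $\wt V$.
\end{lemma}

\begin{proof}
Let $w\colon\R_\sigma\times[0,1]_\tau\to\wt V$ be such a strip. Its energy is at most $E=N+2$. For the arc $\gamma=w(\sigma,\cdot)$ from $T$ to $L$, the quantity
\[
 S(\gamma(0))+\int_\gamma\lambda-P(\gamma(1))
\]
is monotone in $\sigma$ by Stokes' theorem, so it lies in the window. If $\gamma$ has length at most $1$, it stays in a region where $\lambda$ is bounded. Then $S(\gamma(0))$ is bounded, and Lemma~\ref{lem:test} places $\gamma$ in a fixed compact set.

By Cauchy--Schwarz, the other values of $\sigma$ form intervals of total length at most $E$. Over each of these intervals some segment $\{\tau=\mathrm{const}\}$ has image of length at most $E$, again by Cauchy--Schwarz. Cutting along it gives two rectangles. Each has one side on a single tame Lagrangian and its other three sides in a fixed compact set. The monotonicity lemma \cite[Section~4]{Sik} bounds the distance from this set to any point of the rectangle in terms of $E$.
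\end{proof}

\subsection{Chord diagrams}
The Barannikov normal form \cite{Bara} pairs some of the generators and leaves the rest unpaired. In terms of actions, it gives finitely many bars $[t,t')$ and $[t,\infty)$.

To remove the dependence on the window, map $\R\cup\{\infty\}$ to the circle $\R/N\Z$ by reducing $[0,N]$ modulo $N$ and sending everything else to $0$. A bar whose endpoints have distinct images gives a \emph{chord}, that is, an unordered pair of points of the circle. Its \emph{length} is the distance between them. Let $\cD(L)$ be the multiset of chords. Shrinking the window only deletes generators from the normal form, so it does not change $\cD(L)$. The nonzero chord endpoints are exactly the actions in $(0,N)$, with multiplicity.

The \emph{speed} of an isotopy $j_\rho\colon L\to\wt V$ with primitives $P_\rho$ is the function
\[
 \lambda(\partial_\rho j_\rho)-\partial_\rho P_\rho .
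\]
It is the restriction of a generating Hamiltonian, and it equals the derivative of the action along a moving intersection point.

\begin{lemma}[Stability]\label{lem:stable}
Let $L_\rho$, $\rho\in[0,1]$, be a uniformly admissible isotopy with speed in $[\delta_-,\delta_+]$, where $\delta_-\le0\le\delta_+$. Suppose $\cD(L_0)$ and $\cD(L_1)$ are defined. Then they admit a partial matching in which the endpoints of matched chords move by amounts in $[\delta_-,\delta_+]$, and unmatched chords have length at most $\delta_+-\delta_-$.
\end{lemma}

\begin{proof}
Consider first a sufficiently short piece of the isotopy, reparametrized by $[0,1]$, so that $\delta_\pm$ are small. Choose a window whose endpoints stay farther than $\delta_+-\delta_-$ from all the spectra. Over a large compact set the $L_\rho$ are graphs of differentials of small functions. Cutting these functions off outside the set of Lemma~\ref{lem:confine} changes neither the complexes nor the speed bounds. We may thus assume that the isotopy has compact support.

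The proof of Lemma~\ref{lem:confine} also confines continuation strips. The usual energy estimate shows that the two continuation maps raise the action by at most $\delta_+$ and $-\delta_-$, respectively. Their composites are homotopic to the identity through homotopies raising it by at most $\delta_+-\delta_-$; compare \cite{PS}. After a shift by $(\delta_++\delta_-)/2$, the persistence modules are therefore $(\delta_+-\delta_-)/2$-interleaved. The algebraic stability theorem \cite{BL} matches their bars with the stated bounds. The map to the circle preserves these bounds.

In general, subdivide the isotopy, perturb the intermediate Lagrangians to make them transverse, and compose the matchings. The bounds add. The error due to the perturbations is arbitrarily small, and it can be discarded because there are only finitely many matchings.
\end{proof}

\section{Monotone families of leaves}\label{sec:sweep}

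In this section and the next, we fix one exact embedding $W(\varphi_1)\to V(\varphi_0)$ that induces an isomorphism of fundamental groups. We identify both groups with $G$ and regard $\wt W_1$ as a subset of $\wt V_0$. There is a compactly supported function $f$ on $V_0$ with
\[
 \lambda_0=\lambda_1+df\quad\text{on }W_1 .
\]
Put $C=\max|f|$. Fix a test Lagrangian $T$ of $\varphi_0$, with data $a,u,S,\nu$.

For $y\in\Lambda_1$ and $\kappa\ge1$, set
\[
 L_y^\kappa=Z_0^{-\log\kappa}(L_y),\qquad f^\kappa=\kappa^{-1}f\circ Z_0^{\log\kappa},\qquad T_\kappa=Z_0^{\log\kappa}(T).
\]
For fixed $\kappa$, the $L_y^\kappa$ with primitives $f^\kappa$ are uniformly admissible. The Lagrangian $T_\kappa$ is given by $\xi|_{Tu}=\kappa\,dS$, and
\begin{equation}\label{eq:spec}
 \Spec(L_y^\kappa)=\{\text{values of }S-f/\kappa\text{ on }T_\kappa\cap L_y\}.
\end{equation}

\begin{proposition}[Sweeping]\label{prop:sweep}
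For all $A<B$ there is a compact connected set $K\subset\wt\Sigma_1$ with the following property. For every $\kappa\ge1$ and $\eps>0$ there is a nondecreasing map $y\colon[A,B]\to\Lambda_1$ such that, for all $t$,
\[
 L_{y(t)}\cap K\ne\emptyset,\qquad \operatorname{dist}\bigl(t,\Spec(L^\kappa_{y(t)})\bigr)\le\eps .
\]
\end{proposition}

The map $y$ need not be continuous. What matters is that $K$ does not depend on $\kappa$. For the proof, fix $\kappa$ and take
\[
 N=30\,(B-A+\log\nu+C+1).
\]

\subsection{A height function and an intersection number}
By Haefliger--Reeb \cite{HR}, a simply connected second countable one-manifold admits a local homeomorphism to $\R$. Choose an increasing one, $\eta\colon\Lambda_1\to\R$, and regard it as a function on $\wt\Sigma^\kappa=\bigcup_yL_y^\kappa$. Each level $\{\eta=r\}$ is a locally finite union of leaves, and bounds the closed subset $\{\eta\le r\}$.

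Let $\Spec(r)$ be the union of the spectra of the leaves of height $r$. It has measure zero. Let $\cA=S-f^\kappa\colon T\to\R$. The pairs $(r,t)$ with $t\in\Spec(r)$ form the image of $T\cap\wt\Sigma^\kappa$ under $(\eta,\cA)$. Those with $t$ in a given compact interval therefore form a compact set.

For a regular value $t\notin\Spec(r)$ of $\cA$, define
\[
 k(r,t)=\cA^{-1}(t)\cdot\{\eta\le r\}\in\Z/2 .
\]
This is the intersection number in $\wt V_0$ of a locally finite one-cycle and a locally finite three-chain. Their supports meet in a compact set that avoids the boundary of the chain.

\begin{lemma}[Parity]\label{lem:parity}
\leavevmode
\begin{enumerate}
\item The number $k(r,t)$ is constant on every interval of $r$ on which $t\notin\Spec(r)$. It is $0$ for $r\ll0$ and $1$ for $r\gg0$.
\item For $t<t'$, one has $k(r,t)+k(r,t')=\cA^{-1}([t,t'])\cdot\{\eta=r\}$.
\end{enumerate}
\end{lemma}

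\begin{proof}
Part (ii) is the boundary formula for intersection numbers. In (i), only the value for $r\gg0$ needs an argument. It equals $\cA^{-1}(t)\cdot\wt\Sigma^\kappa$. Since the $M_i$ are aspherical, the embedding is a homotopy equivalence. Hence $\wt\Sigma^\kappa/G$ is homologous to $\{0\}\times M_0$. The homology lifts into some $\wt W_0$, which $\cA^{-1}(t)$ meets in a compact set. Outside a compact set, $\cA^{-1}(t)$ agrees with the line $S^{-1}(t)$. By Lemma~\ref{lem:test}, its intersection number with $\{0\}\times\wt M_0$ is $1$.
\end{proof}

\subsection{Small steps}
Only finitely many leaves of height $r$ have an action in $[-1,N+1]$. Make these intersections transverse by small compactly supported Hamiltonian perturbations of the leaves. Let $\cD(r)$ be the union of the resulting diagrams, with each chord labeled by its leaf. The next lemma applies also at heights where $\Lambda_1$ branches.

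\begin{lemma}[Small steps]\label{lem:step}
Given $r\in\R$ and $\delta>0$, there is an open interval $O\ni r$ with the following property. For $r'<r''$ in $O$ and all sufficiently small perturbations, $\cD(r')$ and $\cD(r'')$ admit a partial matching such that
\begin{enumerate}
\item unmatched chords have length at most $\delta$;
\item endpoints of matched chords advance by amounts in $[0,\delta]$;
\item matched chords have labels $y'<y''$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K'$ be a compact set given by Lemma~\ref{lem:confine} for all Lagrangians sufficiently $C^2$-close to a leaf $L_y^\kappa$, with primitives bounded by $C+1$. We take it to contain all generators. Let $y_1,\dots,y_m$ be the leaves of height $r$ that meet $K'$. Choose compact discs $Q_i\subset L_{y_i}^\kappa$ containing $L^\kappa_{y_i}\cap K'$ in their interiors. For $r'$ near $r$, the set $\{\eta=r'\}\cap K'$ lies in disjoint plaques $Q_i(r')$ close to the $Q_i$. Several of these plaques may belong to one leaf.

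We describe them in the model $T_+^*\cO_1$. Take coordinates $(z_1,z_2)$ along a long segment of $y_i$, with $y_i=\{z_2=0\}$ and $z_2$ increasing upward. Let $(\zeta_1,\zeta_2)$ be the dual coordinates, so that $\zeta_2>0$ on $Q_i$. The nearby stable segment of height $r'$ is a graph $z_2=\psi_{r'}(z_1)$. The function $\psi_{r'}$ increases strictly with $r'$, and tends to $0$ in $C^\infty$ as $r'\to r$. Its conormal bundle is $\Gamma(F_{r'})$, where
\[
 F_{r'}=\zeta_2\psi_{r'}(z_1),\qquad
 \Gamma(F)=\{z_2=\partial_{\zeta_2}F,\ \zeta_1=-\partial_{z_1}F\}.
\]
For any function $F(z_1,\zeta_2)$, the form $\lambda_1$ has the primitive $\zeta_2\partial_{\zeta_2}F-F$ on $\Gamma(F)$. It vanishes when $F=F_{r'}$. With these primitives, a path $\Gamma(F^\rho)$ has speed $\partial_\rho F^\rho$. After transfer to $\wt V_0$ and rescaling, the speed is $\kappa^{-1}\partial_\rho F^\rho$.

Choose a cutoff $\chi\colon Q_i\to[0,1]$ supported in the interior and equal to $1$ near $Q_i\cap K'$. Let $L_i(r')$ be $L^\kappa_{y_i}$ with $Q_i$ replaced by $\Gamma(\chi F_{r'})$. If $O$ is small, this Lagrangian agrees with $Q_i(r')$ inside $K'$. Every strip lies in $K'$, and its boundary on a leaf is connected, so this boundary lies in a single plaque. The complex of a leaf of height $r'$ is therefore the direct sum of the complexes of those $L_i(r')$ whose plaques it contains.

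The linear interpolation from $L_i(r')$ to $L_i(r'')$ has speed
\[
 \kappa^{-1}\chi\,(F_{r''}-F_{r'})\in[0,\delta)
\]
when $O$ is small. Since $F_{r'}<F_{r''}$ on the compact disc $Q_i$, this remains true after sufficiently small perturbations. Apply Lemma~\ref{lem:stable} for each $i$. Property (iii) holds because a positive transversal joins $Q_i(r')$ to $Q_i(r'')$.
\end{proof}

\subsection{A chord that crosses the circle}

\begin{proof}[Proof of Proposition~\ref{prop:sweep}]
We may assume $\eps\le1$, and it suffices to obtain the estimate with $2\eps$.

\emph{Step 1: vines.}
For each $r$, choose a regular value $c\in(0,N)\setminus\Spec(r)$ of $\cA$. Then choose $\delta\in(0,\eps]$ and an interval $O$ as in Lemma~\ref{lem:step} such that $c$ is farther than $3\delta$ from $\Spec(r')\cup\{0,N\}$ for all $r'\in O$. By compactness there are $r_0<\dots<r_n$ such that each $[r_j,r_{j+1}]$ lies in one of these intervals, and $\Spec(r)$ misses $[-1,N+1]$ for $r\le r_0$ and for $r\ge r_n$. Write $c_j$ and $\delta_j$ for the numbers attached to $[r_j,r_{j+1}]$.

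Perturb the leaves of each height $r_j$ so slightly that Lemma~\ref{lem:step} applies at every step and the intersection numbers in Lemma~\ref{lem:parity}(ii) for $c_{j-1},c_j$ are unchanged. We also require that every perturbed action in $[0,N]$ lie within $\min_j\delta_j$ of the spectrum of its leaf.

A \emph{vine} is a maximal sequence of chords joined by the successive matchings. Since $\cD(r_0)$ and $\cD(r_n)$ are empty, each vine begins and ends with an unmatched chord. Lift its endpoints to nondecreasing real sequences $t_j^-,t_j^+$ with steps in $[0,\delta_j]$. If the vine begins at index $j+1$, choose the lifts so that $|t^+_{j+1}-t^-_{j+1}|\le\delta_j$. At its last index $j$, the difference $t_j^+-t_j^-$ is within $\delta_j$ of $dN$ for an integer $d$.

\emph{Step 2: some vine has $d\ne0$.}
Suppose not. Let $\ell(j,c)\in\Z/2$ count the points of $c+N\Z$ between $t_j^-$ and $t_j^+$, summed over the vines present at index $j$. From index $j$ to index $j+1$, no endpoint crosses $c_j+N\Z$. A vine that begins or ends at this step has lifts at distance at most $\delta_j$, and contributes nothing. Hence
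\[
 \ell(j,c_j)=\ell(j+1,c_j),\qquad k(r_j,c_j)=k(r_{j+1},c_j).
\]
A chord contributes to $\ell(j,c_{j-1})+\ell(j,c_j)$ exactly when just one of its endpoints lies between $c_{j-1}$ and $c_j$. This sum is thus the parity of the number of generators with action between those two values. By Lemma~\ref{lem:parity}(ii),
\[
 \ell(j,c_{j-1})+\ell(j,c_j)=k(r_j,c_{j-1})+k(r_j,c_j).
\]
It follows that $\ell+k$ has the same value at the first and last indices. But $\ell$ vanishes at both, while $k$ changes from $0$ to $1$. This is a contradiction.

\emph{Step 3: a long sweep.}
Take a vine with $d\neq0$, and name its endpoints so that $d>0$. Let $j_1$ be the first index with $t_j^+-t_j^-\ge2N/3$. Let $j_0$ be the last earlier index with $t_j^+-t_j^-\le N/3$. For $j_0\le j\le j_1$, the chord has length at least $N/3-1\ge N/4$. Since $t_j^-$ is nondecreasing,
\[
 t^+_{j_1}-t^+_{j_0}\ge N/3 .
\]
After translating both lifts by a multiple of $N$, the interval $[t^+_{j_0},t^+_{j_1}]$ contains an interval $I\subset[2,N-2]$ of length $N/10$. For $t\in I$, let $y(t)$ be the label of the vine at the first index $j\geq j_0$ with $t_j^+\ge t$. Then $y$ is nondecreasing, and $t$ is within $2\eps$ of $\Spec(L^\kappa_{y(t)})$.

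\emph{Step 4: independence of $\kappa$.}
Let $y=y(t)$. The isotopy $Z_0^{\log\rho}|_{L_y}$, for $\rho\in[1/\kappa,1]$, runs from $L_y^\kappa$ to $L_y$. Its primitives are $\rho f$. Because $\lambda_0(Z_0)=0$, its speed is $-f$. Our chord has length at least $N/4>2C+2$, so by Lemma~\ref{lem:stable} it is matched in the diagram of every sufficiently small transverse perturbation of $L_y$. Thus $\Spec(L_y)$ meets $[0,N]$, and $L_y$ meets the compact set
\[
 K_0=T\cap\wt\Sigma_1\cap\{-C\le S\le N+C\},
\]
which depends on neither $\kappa$ nor $\eps$.

Finally, replacing $y$ by $ay$ translates the spectrum by $\mp\log\nu$, by \eqref{eq:period}. Since $N/10\ge B-A+\log\nu$, some power of $a$ translates $I$ to an interval containing $[A,B]$. The exponent is bounded in terms of $A,B,N,\nu$. Take for $K$ a compact connected set containing the corresponding finitely many translates of $K_0$.
\end{proof}

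\section{Comparison of periodic leaves}\label{sec:periodic}

We keep the embedding, the test Lagrangian, and the set $K$ associated with $[A,B]$.

\begin{proposition}[Periodic leaves and their order]\label{prop:periodic}
Let $x_1<\dots<x_m$ be leaves in $I(u)$ with $A<S(x_i)<B$, and let $x_i$ be an attracting fixed leaf of $b_i\in G$. Assume that $\varphi_1$ is skew, or that all positive powers of the $b_i$ have cyclic centralizers. Then there are leaves $y_i\in\Lambda_1$ such that
\begin{enumerate}
\item $y_i$ is an attracting fixed leaf of a positive power of $b_i$;
\item $L_{y_i}$ meets $K$;
\item there are sequences $v_i^k\to y_i$ with $v_1^k\le\dots\le v_m^k$ for every $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y_k\colon[A,B]\to\Lambda_1$ be the map of Proposition~\ref{prop:sweep} for $\kappa=k$ and $\eps=k^{-2}$. We treat the indices $i$ in turn, passing to subsequences of $k$ as needed. Write $b=b_i$ and $t_i=S(x_i)$.

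\emph{Step 1: the limiting Lagrangian.}
By Hartman's $C^1$ linearization theorem in the plane \cite{Har}, there are $C^1$ coordinates near the fixed point of $b$ on $x_i$ in which
\[
 b(z_1,z_2)=(\nu_1z_1,\ z_2/\nu_2),\qquad \nu_1,\nu_2>1 .
\]
The $z_1$-axis lies in $x_i$, and the $z_2$-axis lies in the unstable leaf, with its positive orientation. On this axis $z_2$ is a $C^1$ linearizing coordinate. It is therefore a multiple of the Sternberg coordinate, and is smooth.

Some negative iterate of $u$ crosses the $z_1$-axis transversely inside the chart. Fix a small $z_*>0$. The linear formula shows that, for large $n$, the curve $b^{-n}u$ contains a graph $u_n$ over $|z_2|\le z_*$. These graphs converge in $C^1$ to the $z_2$-axis. On them,
\[
 \nu_2^{\,n}\,(S\circ b^n-t_i)\longrightarrow\beta_0z_2\quad\text{in }C^1,
\]
for some $\beta_0>0$. After passing to a subsequence, choose strictly increasing integers $n_k$ such that $\beta_0k\nu_2^{-n_k}$ converges to a number $\beta>(C+2)/z_*$. Then
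\begin{equation}\label{eq:limit}
 k\,(S\circ b^{n_k}-t_i)\big|_{u_{n_k}}\longrightarrow\beta z_2\quad\text{in }C^1 .
\end{equation}
Let $T_\infty$ be the smooth Lagrangian of covectors that are based on the $z_2$-axis and restrict to $\beta\,dz_2$ on it.

\emph{Step 2: a leaf whose iterates meet $K$.}
For $\theta\in[0,1]$, formula \eqref{eq:spec} gives a point of $T_k\cap L_{Y_k(t_i+\theta/k)}$ at which
\[
 |k(S-t_i)-f-\theta|\le1/k .
\]
Let $\Omega_k\subset\wt\Sigma_1$ be the image under $b^{-n_k}$ of the set of these points. At each of them $|k(S-t_i)|\le C+2$, so $\Omega_k$ lies over $u_{n_k}$ for large $k$. Since $\wt\Sigma_1$ lies in some $\wt W_0$, Lemma~\ref{lem:proper} and \eqref{eq:limit} place all these $\Omega_k$ in one compact set. A subsequence of their closures has a Hausdorff limit
\[
 \Omega\subset T_\infty\cap\wt\Sigma_1 .
\]
As $f$ is $G$-invariant, the function $\beta z_2-f$ takes every value in $[0,1]$ on $\Omega$.

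On $T_\infty\cap L_y$ this function is the action, so its values have measure zero by Sard's theorem. Hence $\Omega$ meets infinitely many leaves, and in particular two distinct plaques of one foliation box. Choose a nonperiodic leaf $w$ strictly between these plaques. For all large $k$ there are $t',t''\in[t_i,t_i+1/k]$ with
\[
 Y_k(t')<b^{n_k}w<Y_k(t'').
\]
Set $v_i^k=b^{n_k}w$. This leaf meets $K$, because $K$ is connected and meets the two outer leaves. Since $Y_k$ is nondecreasing, $v_1^k\le\dots\le v_m^k$ for large $k$.

\emph{Step 3: the limit is periodic.}
By compactness of $K$, a subsequence of $v_i^k$ converges to a leaf $y_i$ that meets $K$. Its terms are distinct, and eventually lie in an interval around $y_i$. Two of them are thus comparable, so $w$ is comparable with $gw$ for some $g=b^d$ with $d>0$. Pass to a subsequence on which $n_k$ is constant modulo $d$. Then $v_i^k$ is a subsequence of a strictly monotone sequence $g^jv$, and this whole sequence converges to $y_i$.

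The limits of $g^jv$ form a $g$-invariant set of pairwise non-separated leaves. If $y_i$ is the only limit, as happens when $\varphi_1$ is skew, then $g$ fixes $y_i$. Otherwise the pointwise stabilizer of this set is infinite cyclic, by Theorem~\ref{thm:structure}(ii). It is normalized by $g$, and hence centralized by $g^2$. The centralizer of $g^2$ is cyclic, so this stabilizer contains a positive power of $g$. In both cases a positive power of $b$ fixes $y_i$. The fixed leaf is attracting because $g^jv\to y_i$.
\end{proof}

The order of a non-Hausdorff leaf space need not pass to limits. It does so at solitary leaves.

\begin{lemma}[Limits of comparable leaves]\label{lem:closed}
Let $y,y'$ be solitary leaves. If $v_k\to y$, $v'_k\to y'$, and $v_k\le v'_k$, then $y\le y'$.
\end{lemma}

\begin{proof}
Assume $y\ne y'$, and choose disjoint intervals $J\ni y$ and $J'\ni y'$ containing the tails of the two sequences. After passing to a subsequence, either $v_k\ge y$ for all $k$, or $v_k$ increases strictly to $y$. In the first case $y\le v_k'$.

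In the second case, let $j>k$. All leaves of $J'$ lie on the same side of $v_j$ as $v_j'$, which is the upper side. So $v_j$ separates $v_k$ from $v_k'$, and $v_j\in[v_k,v_k']$. The sequence $(v_j)$ has a limit in this compact interval. That limit is $y$, since $y$ is separated from all other leaves. Again $y\le v_k'$.

Now apply the same argument at the upper end to the inequalities $y\le v_k'$.
\end{proof}

\section{From the leaf space to the flow}\label{sec:flow}

\begin{proposition}[Realization of a conjugacy]\label{prop:realize}
Let $\varphi_0$ and $\varphi_1$ have the same fundamental group $G$. Every $G$-equivariant homeomorphism $h\colon\Lambda_0\to\Lambda_1$ is induced by an orbit equivalence.
\end{proposition}

\begin{proof}
Let $E\subset\wt M_0\times\wt M_1$ consist of the pairs whose weak stable leaves correspond under $h$. Both projections of $E$ are onto and have continuous local sections, obtained from transversals. Since the $M_i$ are compact, there is a compact set $Q\subset E$ such that $GQ$ projects onto both factors. The set $GQ$ is closed, and both projections are proper on it. Call $m_0$ and $m_1$ \emph{partners} if $(m_0,m_1)\in GQ$.

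We claim that points at distance at most $1$ in a leaf have partners at uniformly bounded distance in the corresponding leaf. Otherwise, take a sequence of counterexamples. After translating by $G$ and passing to a subsequence, all four points converge. The two limits in $\wt M_0$ lie on one leaf. So do the two limits in $\wt M_1$, since $GQ$ is closed. A path joining the latter in their leaf lies in a foliation box. The approximating partners lie in this box and on a common leaf, hence in a common plaque. Their distance is therefore bounded, a contradiction.

The same holds with the flows exchanged. Partnership thus defines quasi-isometries from each leaf $x$ to $h(x)$, with uniform constants. Say that an orbit $p\subset x$ \emph{corresponds} to an orbit $q\subset h(x)$ if the induced boundary map takes the backward and forward ideal points of $p$ to those of $q$, in this order. By Theorem~\ref{thm:fan}(i), each of $p$ and $q$ then determines the other. By the Morse lemma, the partners of the points of $p$ follow $q$ at uniformly bounded distance in the leaf.

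Suppose $x$ is an attracting fixed leaf of $g$. Then so is $h(x)$, and $g$ translates the periodic orbits of both leaves forward. The quasi-isometry commutes with $g$, so it preserves the common forward ideal point. Hence every orbit in $x$ corresponds to an orbit in $h(x)$.

Next suppose that $p_n\to p$ and that $p_n$ corresponds to $q_n$. Choose points $m_n\in p_n$ converging to a point of $p$. After passing to a subsequence, their partners converge, and so do points of $q_n$ at bounded distance from these partners. Let $q$ be the orbit through the last limit. It lies in the leaf corresponding to that of $p$. The uniform bounds pass to the limit on each bounded time interval, so $p$ corresponds to $q$.

Since periodic leaves are dense, every orbit $p$ corresponds to a unique orbit $H(p)$. The preceding paragraph also shows that $H\colon\cO_0\to\cO_1$ is continuous. By symmetry it is a homeomorphism. It is equivariant and maps each stable leaf $x$ to $h(x)$, so Theorem~\ref{thm:fan}(ii) applies.
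\end{proof}

\section{Proof of leaf space rigidity}\label{sec:leafproof}

\begin{proof}[Proof of Theorem~\ref{thm:leaf}]
Identify both fundamental groups with $G$. Proposition~\ref{prop:periodic} is available in both directions, and near every leaf, because the intervals $I(u)$ cover the leaf spaces.

\emph{The flows have the same solitary elements.}
Let $b$ be solitary for $\varphi_0$, with fixed leaf $x_b$. By Proposition~\ref{prop:periodic}, a positive power of $b$ has an attracting fixed leaf $y_b\in\Lambda_1$. Suppose some positive power fixed another leaf of $\Lambda_1$. By Theorem~\ref{thm:structure}(i), a negative power of $b$ would have an attracting fixed leaf in $\Lambda_1$. Applying Proposition~\ref{prop:periodic} to the other embedding, a negative power would have an attracting fixed leaf in $\Lambda_0$. This is impossible, since its only fixed leaf is $x_b$, which is repelling.

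So $y_b$ is the only leaf fixed by any positive power of $b$. In particular $b$ fixes it, and $b$ is solitary for $\varphi_1$. The converse follows by symmetry. A skew flow has no solitary elements, whereas every other flow has some. Hence either both flows are skew or neither is.

\emph{Neither flow is skew.}
Two solitary elements have the same fixed leaf exactly when they have a common positive power. Thus $h(x_b)=y_b$ defines an equivariant bijection between the sets of solitary leaves. These sets are dense by Theorem~\ref{thm:structure}(iii).

Proposition~\ref{prop:periodic} and Lemma~\ref{lem:closed} show that $h$ is increasing on the solitary leaves of each $I(u)$. An arbitrary interval with solitary endpoints can be subdivided at solitary leaves into finitely many pieces, each inside some $I(u)$. So $h$ preserves the order, and by symmetry so does $h^{-1}$.

For solitary $x<x'$, the map $h$ is therefore an order isomorphism between dense subsets of $[x,x']$ and $[h(x),h(x')]$. It extends uniquely to an increasing homeomorphism of these intervals. Their interiors cover the leaf spaces, and the extensions agree on overlaps by uniqueness. They define the required homeomorphism.

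\emph{Both flows are skew.}
An increasing homeomorphism of $\R$ has a fixed point as soon as one of its positive powers does. By Proposition~\ref{prop:periodic}, the same elements of $G$ have fixed leaves for the two flows. Theorem~\ref{thm:skew} gives an equivariant homeomorphism $h\colon\Lambda_0\to\Lambda_1=\R$.

Suppose $h$ is decreasing. Choose an interval $[A,B]$ in some $I(u)$ whose image has length less than $1/2$, and periodic leaves $x_1<\dots<x_m$ in its interior. Proposition~\ref{prop:periodic} gives $y_1\le\dots\le y_m$ in a bounded set that does not depend on $m$. Both $y_i$ and $h(x_i)$ are attracting for a positive power of $b_i$, so $y_i\in h(x_i)+\Z$. Since
\[
 -\tfrac12<h(x_{i+1})-h(x_i)<0,
\]
we get $y_{i+1}-y_i>1/2$ for all $i$. This is impossible for large $m$. Hence $h$ is increasing.
\end{proof}

\section{Proof of Anosov Liouville rigidity}\label{sec:mainproof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
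Let $\Phi\colon V(\varphi_0)\to V(\varphi_1)$ be a symplectomorphism. Every symplectomorphism of finite type Liouville manifolds is diffeotopic to an exact one \cite[Lemma~11.2]{CE}, so we may assume that $\Phi$ is exact. The restrictions of $\Phi$ and $\Phi^{-1}$ to the Liouville domains satisfy the hypothesis of Theorem~\ref{thm:leaf}. We obtain an orientation-preserving homeomorphism $\Lambda_0\to\Lambda_1$ that is equivariant for $\Phi_*$. Proposition~\ref{prop:realize} realizes it by an orbit equivalence, which is cooriented and induces $\Phi_*$.

Conversely, let $h$ be a cooriented orbit equivalence. By Lemma~\ref{lem:model}, the orientation of $E^s$ does not affect $V(\varphi_1)$. We may therefore assume that $h$ preserves the orientations of both weak foliations. In this situation \cite[Theorem~C]{BoM} provides an exact symplectomorphism isotopic to $\mathrm{id}_\R\times h$.
\end{proof}

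\section{A single embedding}\label{sec:one}

Sections~\ref{sec:sweep} and~\ref{sec:periodic} use only one embedding, so they also give an obstruction to embeddings.

\begin{corollary}
Suppose $M_0$ is hyperbolic, and there is an exact symplectic embedding $W(\varphi_1)\to V(\varphi_0)$ inducing an isomorphism of fundamental groups. Under this isomorphism, every periodic orbit of $\varphi_0$ has a positive multiple that is freely homotopic to a positive multiple of a periodic orbit of $\varphi_1$.
\end{corollary}

\begin{proof}
Every nontrivial element of $\pi_1M_0$ has cyclic centralizer. Apply Proposition~\ref{prop:periodic} with $m=1$.
\end{proof}

We do not know whether a single such embedding already forces the flows to be orbit equivalent.

\end{document}
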